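\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Ball}{\mathcal B}
\newcommand{\Mag}{\mathcal M}
\newcommand{\Dis}{\mathcal D}
\newcommand{\Cn}{\mathbf C}
\newcommand{\XX}{\mathbf X}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}{\preceq}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\off}{\text{ off }}
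\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Var}{Var}

\title{Critical and slightly supercritical percolation\\
on the discrete torus in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bond percolation on the torus $\Z_n^d$, $d>6$, assuming only that the critical
two-point function of $\Z^d$ has order $|x|^{2-d}$. This covers the nearest-neighbor model for
every $d\ge 11$. We prove that, as $p$ crosses the scaling window, the rescaled component sizes
converge as a process to Aldous' standard multiplicative coalescent. Above the window we prove
that for \emph{every} $\eps\to0$ with $\eps^3n^d\to\infty$, the largest component at
$p_c(\Z^d)+\eps$ has $(\Theta+o(1))\eps n^d$ vertices and the second largest has
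$o(\eps n^d)$, where $\Theta>0$ is a constant. The first result extends the main theorem of
Blanc-Renaudie and Nachmias, and the second answers their question on the size of the largest
component. As a consequence, the percolation probability of $\Z^d$ satisfies
$\theta(p)\sim\Theta\,(p-p_c)$ as $p\downarrow p_c$.
\end{abstract}

\section{Introduction}

The giant component of the Erd\H{o}s--R\'enyi graph $G(N,(1+\eps)/N)$ is formed in two stages.
While $\eps$ has order $N^{-1/3}$, components with order $N^{2/3}$ vertices merge according to
the multiplicative coalescent \cite{Ald}. As soon as $N^{-1/3}\ll\eps\ll1$, one component of size
$(2+o(1))\eps N$ dominates all others \cite{Bol,Luc}. Percolation on a torus of dimension $d>6$ is
expected to go through the same two stages. Blanc-Renaudie and Nachmias \cite{BN} identified the
law of the component sizes at any one point of the first stage, when the degree is a sufficiently
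large constant. Here we establish both stages, with no assumption that the degree is large.

We equip $\Z^d$ and $\Z_n^d$ either with the nearest-neighbor edges or with the spread-out edges
$\{x,y\}$, $0<\|x-y\|_\infty\le L$. We write $V=n^d$ and $p_c=p_c(\Z^d)$. Throughout the paper,
{\bf high dimensions} means that $d>6$ and that on $\Z^d$
\begin{equation}\tag{T}\label{T}
\PP_{p_c}(0\lr x)\asymp \max(1,\|x\|_\infty)^{2-d}.
\end{equation}
This is known for the nearest-neighbor model when $d\ge11$ \cite{Hara,FH} and for sufficiently
spread-out models when $d>6$ \cite{HHS}. It is conjectured whenever $d>6$.

Let $\ell^2_\downarrow$ be the set of non-increasing non-negative sequences in $\ell^2$. In a
multiplicative coalescent, any two masses $x$ and $y$ merge at rate $xy$. The \emph{standard} one,
$(\ZZ_\lambda)_{\lambda\in\R}$, is the one for which $\ZZ_\lambda$ has the law of the ordered
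excursion lengths of $W(t)+\lambda t-t^2/2$ above its running minimum, where $W$ is a Brownian
motion \cite{Ald}. We couple percolation for all $p$ in the usual monotone way and list the
components as $\Cl_1(p),\Cl_2(p),\dots$ in non-increasing order of size.

\begin{theorem}\label{thm:window}
Consider the discrete torus in high dimensions. There are constants $\Cn,\Cn'\in(0,\infty)$ with
the following property. Let $\beta_n\to0$ and set
\[
p_n(\lambda)=p_c+(\Cn\lambda+\beta_n)V^{-1/3},\qquad
\XX_n(\lambda)=\Cn'V^{-2/3}\big(|\Cl_j(p_n(\lambda))|\big)_{j\ge1}.
\]
Then $(\XX_n(\lambda))_\lambda$ converges in law to $(\ZZ_\lambda)_\lambda$, both in
finite-dimensional distributions and in the Skorokhod space $D(I,\ell^2_\downarrow)$ for every
compact interval $I$.
\end{theorem}

\begin{remark}\label{rmk:const}
In terms of the constants of Theorem~\ref{thm:Zd} below, $\Cn=\Cn_1\Cn_2^{2/3}$ and
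$\Cn'=\Cn_2^{1/3}$, as in \cite{BN}. We also set $\Theta=2/(\Cn_1\Cn_2)$.
\end{remark}

The main result of \cite{BN}, Theorem 1.1 there, is the convergence of $\XX_n(\lambda)$ for a single
$\lambda$, when $d$ (nearest-neighbor case) or $L$ (spread-out case) exceeds an unspecified
constant. From it the authors deduce the component sizes at $p_c+\eps$ provided
$\eps V^{1/3}\to\infty$ slowly enough \cite[Corollary 1.3]{BN}. They pose the full range
$V^{-1/3}\ll\eps\ll1$ as an open problem \cite[Remark 1.12]{BN}. We solve this problem for the
largest component.

\begin{theorem}\label{thm:giant}
Consider the discrete torus in high dimensions at $p=p_c+\eps(n)$, where $\eps(n)\to0$ and
$\eps(n)V^{1/3}\to\infty$. Then
\[
\frac{|\Cl_1|}{\eps V}\longrightarrow\Theta
\qquad\text{and}\qquad
\frac{|\Cl_2|}{\eps V}\longrightarrow0
\]
in probability and in $L^1$.
\end{theorem}

Our last result concerns the infinite lattice. Let $\Cl$ be the cluster of the origin,
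$\chi_\Z(p)=\E_p|\Cl|$ and $\theta(p)=\PP_p(|\Cl|=\infty)$. Barsky and Aizenman \cite{BA} proved that
$\theta(p)\asymp p-p_c$. We show that $\theta$ has a right derivative at $p_c$ and that two
subcritical amplitudes determine it.

\begin{theorem}\label{thm:Zd}
Consider $\Z^d$ in high dimensions. There are $\Cn_1,\Cn_2\in(0,\infty)$ such that
\begin{align}
\chi_\Z(p)\sim\frac{\Cn_1}{p_c-p},\qquad \E_p|\Cl|^2&\sim\Cn_2\,\chi_\Z(p)^3
&&\text{as }p\uparrow p_c,\label{eq:sub}\\
\theta(p)&\sim\frac{2}{\Cn_1\Cn_2}\,(p-p_c)&&\text{as }p\downarrow p_c.\label{eq:theta}
\end{align}
\end{theorem}

\noindent For large $d$ or $L$, \eqref{eq:sub} is \cite[Theorem 1.5]{BN}. As far as we know,
\eqref{eq:theta} is new even in that case.

\subsection{Remarks}

\begin{remark}
The proof explains why $p_c$ corresponds to $\lambda=0$, a coincidence noted in
\cite[Remark 1.7]{BN}. At $p_n(\lambda)$ one has
$V^{1/3}(\chi_\T^{-1}-\chi_\Z^{-1})=O(\lambda^{-2})$ as $\lambda\to-\infty$, where $\chi_\T$ is the
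torus susceptibility. This rules out a shift of the window; see Section~\ref{sec:entrance}.
\end{remark}

\begin{remark}
We do not determine the order of $|\Cl_2|$ in Theorem~\ref{thm:giant}. The order
$\eps^{-2}\log(\eps^3V)$, obtained in \cite{BN} just above the window, cannot persist for all
$\eps\to0$. Indeed, at a fixed $p>p_c$, sealing off a box of side $k$ and opening its boundary
layer costs $e^{-O(k^{d-1})}$ and yields a component of order $k^d$. So
$|\Cl_2|\ge c(p)(\log V)^{d/(d-1)}$ with high probability, and therefore
$|\Cl_2|\gg\eps^{-2}\log V$ if $\eps\to0$ slowly enough.
\end{remark}

\begin{remark}
Our arguments give no rate of convergence. They also do not address the metric structure of the
components, for which a limit theorem is announced in \cite{BN}.
\end{remark}

\subsection{Brief background}

Aizenman and Newman \cite{AN} introduced the triangle condition, which \eqref{T} implies, and Hara
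and Slade \cite{HS} verified it by the lace expansion. Borgs, Chayes, van der Hofstad, Slade and
Spencer \cite{BCHSS} carried this theory to finite graphs and found a window of width $V^{-1/3}$ with
components of order $V^{2/3}$. Above the window they proved the upper bound $O(\eps V)$ on $|\Cl_1|$.
Heydenreich and van der Hofstad \cite{HH} placed $p_c$ inside the window, and Hutchcroft, Michta
and Slade \cite{HMS} did so under \eqref{T} alone. On the hypercube, the slightly supercritical giant
was found by van der Hofstad and Nachmias \cite{HN}, and the critical scaling limit by
Blanc-Renaudie, Broutin and Nachmias \cite{BBN}. On the torus, \cite[Remark 1.12]{BN} announces work
of Blanc-Renaudie giving orders of magnitude for $V^{-1/3}\ll\eps\ll(\log V)^{-C}$.

On $\Z^d$, the incipient infinite cluster (IIC) was constructed by van der Hofstad and J\'arai
\cite{HJ}. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} constructed it under \eqref{T},
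uniformly in the conditioning, and their theorem is an essential input for us. Blanc-Renaudie and
Hutchcroft \cite{BH} obtained the super-Brownian limit of large critical clusters. The work closest
to Theorem~\ref{thm:giant} is that of Gu, Hutchcroft and Li \cite{GHL}. For $d\ge9$, under an
asymptotic form of \eqref{T}, they develop a block renormalization at the correlation length
$(p-p_c)^{-1/2}$ and use it to estimate the diffusivity, the time constant and the slab thresholds
up to constants. We renormalize at the same scale. Our blocks must capture all but a negligible
fraction of the vertices in large clusters, and we build them by a different argument that applies
for all $d>6$.

\subsection{Notations and terminology}

\noindent{\bf Torus and lattice notation.} The degree is $m$, and $L=1$ in the nearest-neighbor case.
On either graph, $|x|$ is the $\ell_\infty$ distance to the origin, $\langle x\rangle=\max(1,|x|)$,
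$B_r=\{x:|x|\le r\}$ and $g(x)=\langle x\rangle^{2-d}$. Convolution is denoted by $\star$. Recall that
$g\star g\pe\langle x\rangle^{4-d}$ and $g\star g\star g\pe\langle x\rangle^{6-d}$.

\medskip\noindent{\bf Asymptotic notation.} We write $a\pe b$ if $a\le Cb$ with $C$ depending on $d$ and
$L$ only. Under a hypothesis $p\le p_c+O(V^{-1/3})$, $C$ may also depend on the constant in that
hypothesis. In $o(\cdot)$ all auxiliary parameters are held fixed. A quantity is $o_r(1)$ if the
$\limsup$ of its absolute value, taken with $r$ fixed, tends to $0$ as $r\to\infty$. The
{\bf subcritical limit} means either $q\uparrow p_c$ on $\Z^d$, or any sequence of tori with
$q\to p_c$ and $(p_c-q)V^{1/3}\to\infty$.

\medskip\noindent{\bf Percolation notation.} Edges carry independent uniform labels, and $\omega_p$
is the set of edges with label at most $p$, called $p$-open. The cluster of $x$ is $\Cl(x)$, and
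$\Cl^{[r]}(x)$ is its cluster in the subgraph induced by $x+B_r$. We omit $x$ when $x=0$. Set
\[
\tau_p(x)=\PP_p(0\lr x),\quad T_p=\tau_p\star\tau_p,\quad \chi(p)=\E_p|\Cl|,\quad
\Mag(p,s)=\E_p\min(1,|\Cl|/s),
\]
with an index $\Z$ or $\T$ when the graph needs to be specified. An \emph{obstacle} $S$ is a set of
vertices and edges. The words ``off $S$'' and a superscript $S$ refer to the graph with $S$ deleted;
thus $\tau_p^S(x,y)=0$ if $x\in S$. The ball of radius $\ell$ around $x$ in the graph distance of the
open subgraph (the \emph{intrinsic} distance) is $\Ball(x,\ell)$, and $\rad(x)$ is the supremum of
the intrinsic distances from $x$ to points of $\Cl(x)$. For distinct components $A,B$, the number of
edges joining them is $\Delta_{A,B}$.

The BK inequality gives the tree-graph bounds \cite{AN}
\begin{equation}\label{eq:tree}
\sum_x\PP_p(x\lr y,\ x\lr z)\le\chi(p)T_p(y-z),\qquad \E_p|\Cl|^k\le C(k)\chi(p)^{2k-1},
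\end{equation}
and, for an obstacle $S$ and a vertex set $S'$,
\begin{equation}\label{eq:off}
0\le\tau_p^S(x,y)-\tau_p^{S\cup S'}(x,y)\le\sum_{z\in S'}\tau_p(x-z)\tau_p(z-y).
\end{equation}
Let $E$ be the event that some path from a given family of paths of length at most $\ell$ is open.
Given $\omega_p$, a $p$-open path from the family is $q$-open with probability at least
$(q/p)^\ell$. Hence
\begin{equation}\label{eq:short}
\PP_p(E)\le(p/q)^\ell\,\PP_q(E)\qquad(q\le p).
\end{equation}
We use without comment that $\tau_p(x)\asymp\tau_p(y)$ for neighbors $x\sim y$ and $p$ near $p_c$.

\subsection{About the proof}

As in \cite{BBN,BN}, and earlier in \cite{BBSW}, we view the components as a coalescent. Two
components $A$ and $B$ merge at a rate proportional to $\Delta_{A,B}$. The main step towards
Theorem~\ref{thm:window} is that this rate is multiplicative.

\begin{theorem}\label{thm:goal}
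Consider the discrete torus in high dimensions at $p=p_c+O(V^{-1/3})$, and fix $\eta>0$. Then
\[
V^{-1/3}\max_{\substack{A\ne B\\ |A|,|B|\ge\eta V^{2/3}}}
\Big|\Delta_{A,B}-\frac{1-p_c}{\Cn_1}\,\frac{|A||B|}{V}\Big|\longrightarrow0
\quad\text{in probability},
\]
where the maximum is over pairs of components.
\end{theorem}

To prove it we condition on $A$ and explore $B$ one $q$-cluster at a time, where
$V^{-1/3}\ll p_c-q\ll n^{-2}$. This range is non-empty because $d>6$. The first inequality makes the
pieces small compared with $B$, so that $\Delta_{A,B}$ and $|B|$ are close to their compensators.
The second makes a large piece spread uniformly over the torus, so that the two compensators are
proportional.

For Theorem~\ref{thm:giant} we first deduce from Theorem~\ref{thm:window} that vertices in large
clusters have density about $\Theta\eps$. It remains to show that these clusters merge. Edges between
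distinct large clusters are rare, because opening one lowers the number of such clusters. Suppose
two vertices at distance $R$ lie in distinct large clusters. Inserting a subcritical path between them
creates such an edge, unless the path hits a large cluster on its way. This has probability about
$\eps R^2$. At $R=\kappa\eps^{-1/2}$ the error is thus $\kappa^2$, while only order $1/\kappa$ steps of
length $R$ are needed to cross the correlation length. This gain is enough to start a renormalization.

\subsubsection{Comparison with \cite{BN}}

In \cite{BN} the coalescent is started at $p_c-V^{-1/3+\eta}$. This requires control of the matrix
$\Delta$ with a polynomial error, which is obtained there by a spectral contraction that uses the
largeness of the degree. We start at $p_n(-k)$, let $n\to\infty$, and only then let $k\to\infty$. With
the limits in this order the qualitative Theorem~\ref{thm:goal} is enough. No theorem of \cite{BN} is
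used below; the arguments adapted from it are credited where they appear.

\subsection{Building blocks}\label{sec:blocks}

\subsubsection{Past results}

\begin{theorem}\label{thm:past}
On $\Z^d$ in high dimensions the following hold.
\begin{enumerate}
\item[(i)] \cite{AN,BA} $\chi_\Z(q)\asymp(p_c-q)^{-1}$ for $q<p_c$, and
$\PP_{p_c}(|\Cl|\ge k)\pe k^{-1/2}$.
\item[(ii)] \cite{KN11} $\PP_{p_c}(0\lr B_r^c)\pe r^{-2}$.
\item[(iii)] \cite[Theorem 1.1]{HMS} There is $c>0$ with
$\tau_q(x)\pe g(x)\exp(-c|x|\sqrt{p_c-q})$ for $q\le p_c$.\footnote{In \cite{HMS} the spread-out
edges are defined by the $\ell_1$ norm. The choice of norm is immaterial there, and like \cite{BN} we
apply that paper to the $\ell_\infty$ model.}
\item[(iv)] \cite{CH}, see \cite[Section 2.1]{CCHS}:
$\PP_{p_c}(0\lr x\text{ in }B_{4R})\succeq g(x)$ for $x\in B_{3R}$.
\item[(v)] \cite[Theorem 1.1]{CCHS} There is a probability measure $\nu$, the IIC, such that
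$\PP_{p_c}(\,\cdot\mid0\lr U_r\off S_r)\to\nu$ weakly as $r\to\infty$, whenever $U_r,S_r$ are vertex
sets disjoint from $B_r$ and the conditioning event has positive probability.
\end{enumerate}
\end{theorem}

For $x\in\ell^2_\downarrow$ put $\sigma_j(x)=\sum_ix_i^j$. Join each pair $i,i'$ at an independent
exponential time of rate $x_ix_{i'}$, and let $\MC(x,t)$ be the ordered list of component masses at
time $t$.

\begin{theorem}[Aldous {\cite[Propositions 4, 5 and Lemma 17]{Ald}}]\label{thm:aldous}\
\begin{enumerate}
\item[(i)] $\MC(x,t)\in\ell^2_\downarrow$ almost surely.
\item[(ii)] If $y$ and $x$ list the component masses of a vertex-weighted graph and of a subgraph of it,
then $\|y-x\|_2^2\le\sigma_2(y)-\sigma_2(x)$.
\item[(iii)] If finite vectors $x^k$ and times $t_k$ satisfy $\sigma_3(x^k)/\sigma_2(x^k)^3\to1$,
$t_k-1/\sigma_2(x^k)\to\lambda$ and $x^k_1/\sigma_2(x^k)\to0$, then $\MC(x^k,t_k)\to\ZZ_\lambda$ in
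law in $\ell^2_\downarrow$.
\end{enumerate}
\end{theorem}

\subsubsection{Near-critical estimates}

The next three lemmas are variants of known bounds. In them $\eps>0$ is small, $M,M'\ge1$,
$s=M\eps^{-2}$ and $\ell=\lceil M'/\eps\rceil$.

\begin{lemma}\label{lem:apriori}
For $p\in[p_c,p_c+2\eps]$, on every subgraph of $\Z^d$ or $\Z_n^d$,
\begin{gather}
\PP_p(\rad(x)\ge1/\eps)\pe\eps,\qquad \PP_p(|\Cl(x)|\ge k)\pe k^{-1/2}+\eps,\label{eq:tail}\\
\PP_p\big(\rad(x)\ge3\ell,\ |\Ball(x,3\ell)|\le s\big)\pe\eps M/M'.\label{eq:thin}
\end{gather}
In particular $\Mag(p,s)\pe\eps$. On the torus,
\begin{align}
\tau_q(x)&\pe g(x)+\frac1{\eps V},& T_q(x)&\pe\langle x\rangle^{4-d}+\frac1{\eps^2V}
&&\text{for }q=p_c-\eps,\label{eq:platq}\\
\chi(p)&\pe V^{1/3},& T_p(x)&\pe\langle x\rangle^{4-d}+V^{-1/3}
&&\text{for }p\le p_c+O(V^{-1/3}).\label{eq:platp}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:compare}
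The size of the cluster on the torus is stochastically dominated by that on $\Z^d$. For $q=p_c-\eps$
and $p=p_c+\eps$,
\begin{gather}
\chi_\Z(q)-\chi_\T(q)\pe\frac{\eps^{-1}}{\eps^3V},\qquad
\E_q|\Cl_\Z|^2-\E_q|\Cl_\T|^2\pe\frac{\eps^{-3}}{\sqrt{\eps^3V}},\label{eq:compsub}\\
\Mag_\Z(p,s)-\Mag_\T(p,s)\pe\eps\Big(\frac M{M'}+\frac{e^{CM'}}{\eps^3V}\Big).\label{eq:compsup}
\end{gather}
In particular $\chi(q)\asymp(p_c-q)^{-1}$ in the subcritical limit.
\end{lemma}

\begin{lemma}\label{lem:lower}
There is $c_0>0$ such that $q_R:=p_c-c_0R^{-2}$ satisfies
$\PP_{q_R}(0\lr x\text{ in }B_{4R})\succeq R^{2-d}$ for all $R\ge1$ and $x\in B_{3R}\subset\Z^d$.
\end{lemma}

\subsubsection{Estimates involving the IIC}

A function $f$ of the configuration is \emph{local} if it depends on a fixed finite set of edges. Its
translate to $y$ is denoted by $f^{(y)}$. The next lemma is a summed, near-critical form of the
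``two-blob'' estimate of \cite{BH}, where it is suggested that such an estimate should follow from
\cite{CCHS}.

\begin{lemma}\label{lem:mix}
Let $f_1,f_2$ be local. If $p\to p_c$ and $\chi(p)$ is finite and tends to infinity, on $\Z^d$ or along
a sequence of tori, then
\[
\sum_y\Big|\E_p\big[f_1f_2^{(y)};\,0\lr y\big]-\nu(f_1)\nu(f_2)\tau_p(y)\Big|=o(\chi(p)).
\]
\end{lemma}

For a finite obstacle $S$, let $E_S$ be the event that the edges in $S$ and the edges touching a vertex
of $S$ are all closed. Set $\Es(0,S)=\nu(E_S)/\PP_{p_c}(E_S)$ and $\Es(u,S)=\Es(0,S-u)$. For $y\neq0$ we
have $\tau_p^S(0,y)=\PP_p(0\lr y\mid E_S)$. So Lemma~\ref{lem:mix} gives, for fixed $S$ and $S'$,
\begin{equation}\label{eq:Es}
\sum_y\Big|\tau_p^{S\cup(y+S')}(0,y)-\Es(0,S)\Es(0,S')\tau_p(y)\Big|=o(\chi(p)).
\end{equation}
It follows that $\Es$ takes values in $[0,1]$ and is non-increasing in $S$. We define
\begin{equation}\label{eq:alpha}
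f_r=\sum_{u\sim0}\Es(u,\Cl^{[r]}),\qquad\alpha_r=\nu(f_r),\qquad\alpha=\lim_{r\to\infty}\alpha_r,
\end{equation}
where the limit exists by monotonicity.

\begin{lemma}\label{lem:loc}
Let $q$ be in the subcritical limit and $h=g+\tau_q$. On $\Z^d$ let $p=q$, and on the torus let
$q\le p\le p_c+O(V^{-1/3})$. Then
\[
\sum_{z\notin B_r}T_p(z)h(z)=o_r(1),\qquad
\E_p\Big[|\Cl|\sum_{z\in\Cl\setminus\Cl^{[r]}}h(z)\Big]=o_r(1)\chi(p).
\]
The second bound remains true if both clusters are taken off a fixed finite set of edges.
\end{lemma}

\begin{lemma}\label{lem:const}
We have $\alpha>0$, and \eqref{eq:sub} holds with $\Cn_1=(1-p_c)/\alpha$ and some
$\Cn_2\in(0,\infty)$.
\end{lemma}

\begin{lemma}\label{lem:flat}
On the torus, if $V^{-1/3}\ll p_c-q\ll n^{-2}$, then $\sum_x|\tau_q(x)-\chi(q)/V|=o(\chi(q))$.
\end{lemma}

\subsection{Organization}

Section~\ref{sec:window} derives Theorem~\ref{thm:window} from Theorem~\ref{thm:goal}, which is proved
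in Section~\ref{sec:goal}. Section~\ref{sec:super} proves Theorem~\ref{thm:giant} and
\eqref{eq:theta}. The building blocks come last: those involving the IIC, including \eqref{eq:sub}, in
Section~\ref{sec:iic}, and the others in Section~\ref{sec:near}. The logical order of the sections is
\ref{sec:near}, \ref{sec:iic}, \ref{sec:goal}, \ref{sec:window}, \ref{sec:super}.

\section{Proof of Theorem~\ref{thm:window} given Theorem~\ref{thm:goal} and
Section~\ref{sec:blocks}}\label{sec:window}

\subsection{Discarding small components}

Fix $\lambda_0<\lambda_1$ and write $p_i=p_n(\lambda_i)$. Give a component $A$ of $\omega_{p_0}$ the
mass $x_A=\Cn'V^{-2/3}|A|$, and call it \emph{small} if $x_A\le\eta$, where $\eta\in(0,1)$. For
$\lambda\ge\lambda_0$, define $\XX_n^\eta(\lambda)$ as $\XX_n(\lambda)$, but on the torus with the
small components deleted. The following count of pairs is adapted from \cite{BBN,BN}.

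\begin{lemma}\label{lem:small}
$\E\sup_{\lambda\in[\lambda_0,\lambda_1]}\|\XX_n(\lambda)-\XX_n^\eta(\lambda)\|_2^2\pe\sqrt\eta$.
\end{lemma}

\begin{proof}
Let $N$ be the number of ordered pairs $(x,y)$ joined by a self-avoiding $p_1$-open path, possibly of
length $0$, that visits a small component. By Theorem~\ref{thm:aldous}(ii), the supremum is at most
$\Cn'^2V^{-4/3}N$.

Condition on a set $A$ being a component of $\omega_{p_0}$. The edges leaving $A$ are then
independently $p_1$-open with probability $\rho\pe V^{-1/3}$, and the edges not touching $A$ are
unaffected. A self-avoiding path through $A$ contains disjoint connections from $x$ to its first visit
to $A$ and from its last visit to $y$. By the BK inequality and \eqref{eq:platp}, the expected number of
pairs joined through $A$ is at most $|A|^2(1+m\rho\chi(p_1))^2\pe|A|^2$. Hence by \eqref{eq:tail},
\[
\E N\pe V\,\E_{p_0}\big[|\Cl|;\ \Cn'|\Cl|\le\eta V^{2/3}\big]\pe\sqrt\eta\,V^{4/3}.\qedhere
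\]
\end{proof}

\subsection{Subsequential limits}

We have $\E\sigma_2(\XX_n(\lambda_0))=\Cn'^2V^{-1/3}\chi(p_0)\pe1$. Together with
Lemma~\ref{lem:small}, this shows that $\XX_n(\lambda_0)$ is tight in $\ell^2_\downarrow$.

\begin{lemma}\label{lem:subseq}
If $\XX_n(\lambda_0)\to Y$ in law along a subsequence, then along it $\XX_n$ converges on
$[\lambda_0,\lambda_1]$ to $\MC(Y,\cdot-\lambda_0)$, in both senses of Theorem~\ref{thm:window}.
\end{lemma}

\begin{proof}
Let $\eta$ not be an atom of the law of any coordinate of $Y$, and let $Y^\eta$ consist of the
coordinates exceeding $\eta$. Then $\XX_n^\eta(\lambda_0)\to Y^\eta$, and the number of coordinates
converges as well. For distinct components $A,B$ of $\omega_{p_0}$ that are not small, consider the
first $\lambda$ at which an edge between them opens. Given $\omega_{p_0}$ these times are independent.
The time for $A,B$ exceeds $\lambda_0+t$ with probability
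\[
\Big(1-\frac{\Cn tV^{-1/3}}{1-p_0}\Big)^{\Delta_{A,B}}.
\]
By Theorem~\ref{thm:goal} and the identity $\Cn=\Cn_1\Cn'^2$, this differs from $e^{-tx_Ax_B}$ by a term
tending to $0$ in probability, uniformly in $A,B$. The finitely many limiting times are almost surely
distinct and have no atoms. So $\XX_n^\eta\to\MC(Y^\eta,\cdot-\lambda_0)$ in both senses.

By Lemma~\ref{lem:small}, $\XX_n$ is approximated in the uniform norm by these tight sequences, so it is
tight in the Skorokhod space. By Theorem~\ref{thm:aldous}(i),(ii) and monotone convergence,
$\MC(Y^\eta,t)\to\MC(Y,t)$ almost surely as $\eta\to0$. This identifies the finite-dimensional
distributions of the limit.
\end{proof}

\subsection{Identifying the limit}\label{sec:entrance}

By Lemma~\ref{lem:subseq}, it remains to show that $\XX_n(\lambda)\to\ZZ_\lambda$ for each fixed
$\lambda$. Every subsequence has a further subsequence along which $\XX_n(-k)$ converges in law, to $Y_k$
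say, for all integers $k\ge1$. Along it, $\XX_n(\lambda)\to\MC(Y_k,k+\lambda)$ for every $k>-\lambda$. In
particular the law of $\MC(Y_k,k+\lambda)$ does not depend on $k$.

Write $\sigma_j$ for $\sigma_j(\XX_n(-k))$. By \eqref{eq:sub}, \eqref{eq:compsub}, \eqref{eq:tree} and
Remark~\ref{rmk:const}, with constants independent of $k$ and for $n$ large in terms of $k$,
\[
|\E\sigma_2-k^{-1}|\pe k^{-4},\qquad|\E\sigma_3-k^{-3}|\pe k^{-9/2},\qquad
\E\sigma_4\pe k^{-5},\qquad\E\sigma_6\pe k^{-9}.
\]
Given one component, the remaining configuration is percolation on a subgraph. Therefore
$\E\sum_{A\ne B}|A|^j|B|^j\le(\E\sum_A|A|^j)^2$, that is,
\begin{equation}\label{eq:var}
\Var\sigma_j\le\E\sigma_{2j}.
\end{equation}
The functions $\sigma_j$, $j\ge2$, are continuous on $\ell^2_\downarrow$. By Chebyshev's and Markov's
inequalities, the three sequences
\[
k^{5/2}\big(\sigma_2(Y_k)-k^{-1}\big),\qquad k^{9/2}\big(\sigma_3(Y_k)-k^{-3}\big),\qquad
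k^5\sigma_4(Y_k)
\]
are tight. So the three conditions of Theorem~\ref{thm:aldous}(iii) hold in probability for $Y_k$ and
$t_k=k+\lambda$. Choose $\eta_k$ so small that they also hold for the finite vectors $Y_k^{\eta_k}$, and
that $\MC(Y_k,t_k)-\MC(Y_k^{\eta_k},t_k)\to0$ in probability. Applying that theorem conditionally on
$Y_k$ gives $\MC(Y_k,k+\lambda)\to\ZZ_\lambda$ in law. Since this law does not depend on $k$, it is the
law of $\ZZ_\lambda$. \qed

\section{Edges between two large components}\label{sec:goal}

In this section we prove Theorem~\ref{thm:goal}. Let $p=p_c+O(V^{-1/3})$ and $q=p_c-\delta$, where
$\delta=V^{-1/6}n^{-1}$. Since $d>6$,
\[
V^{-1/3}\ll\delta\ll n^{-2},\qquad p-q\asymp\delta,\qquad\chi(q)\asymp\delta^{-1}=o(V^{1/3}).
\]

\subsection{The exploration}

Let $a,b$ be independent uniform vertices, and let $A$ be the $p$-cluster of $a$. If $b\in A$, put
$B=\emptyset$ and regard all sums over $i$ below as empty. Otherwise let $B$ be the $p$-cluster of $b$,
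which we explore as follows.

Start with $D_1=\emptyset$ and $u_1=b$. At step $i$, let $P_i$ be the $q$-cluster of $u_i$ off
$A\cup D_i$. Reveal the labels of all edges touching $P_i$ and put $D_{i+1}=D_i\cup P_i$. Let $u_{i+1}$
be the first vertex outside $D_{i+1}$, in a fixed order, that is joined to $D_{i+1}$ by a $p$-open edge.
If there is none, stop. The sets $P_i$ partition $B$. Let $\mathcal F_i$ be generated by $A$, $b$ and
the steps before step $i$. Given $\mathcal F_i$, the labels of the edges not touching $A\cup D_i$ are
independent and uniform.

\begin{claim}\label{clm:seeds}
For all vertices $u,z$,
\[
\PP(\exists i:u_i=u\mid A)\pe\delta V^{-2/3},\qquad
\PP(\exists i:u_i=u,\ z\in D_i\mid A)\pe\delta V^{-2/3}\,T_p(u-z).
\]
\end{claim}

\begin{proof}
The case $i=1$ contributes $1/V\le\delta V^{-2/3}$ to the first probability and nothing to the second.
If $u=u_i$ with $i\ge2$, then some edge $u'u$ with $u'\in D_i$ has its label in $(q,p]$. Moreover $b$ is
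joined to every vertex of $D_i$ by a $p$-open path off $A$ that avoids this edge. The label contributes a
factor $p-q$. Averaging the connection probabilities over $b$ contributes at most $\chi(p)/V$ and
$\chi(p)T_p(u'-z)/V$ respectively, by \eqref{eq:tree}. Now use \eqref{eq:platp}.
\end{proof}

Let $w(y)$ be the number of neighbors of $y$ in $A$. Then $\Delta_{A,B}=\sum_i\sum_{y\in P_i}w(y)$ and
$|B|=\sum_i|P_i|$. The compensators of these two sums are
\[
\widetilde\Delta=\sum_i\sum_{v\in A}\sum_{y\sim v}\tau_q^{A\cup D_i}(u_i,y),\qquad
\widetilde B=\sum_i\sum_y\tau_q^{A\cup D_i}(u_i,y).
\]

\begin{lemma}\label{lem:mart}
$\E(\Delta_{A,B}-\widetilde\Delta)^2=o(1)$ and
$\E\big[(|A|/V)^2(|B|-\widetilde B)^2\big]=o(1)$.
\end{lemma}

\begin{proof}
Both differences are sums of martingale increments. By orthogonality, Claim~\ref{clm:seeds} and
\eqref{eq:tree},
\begin{align*}
\E(\Delta_{A,B}-\widetilde\Delta)^2
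&\pe\delta V^{-2/3}\sum_{u,y,y'}\E[w(y)w(y')]\,\PP_q(u\lr y,\ u\lr y')\\
&\pe V^{-2/3}\sum_{y,y'}\E[w(y)w(y')]\,T_q(y-y').
\end{align*}
Since $a$ is uniform, $\E[w(y)w(y')]\pe V^{-2/3}T_p(y-y')$. By \eqref{eq:platq} and \eqref{eq:platp},
the last expression is therefore at most a constant times
\[
V^{-1/3}\sum_zT_p(z)T_q(z)\pe V^{-1/3}\Big(\sum_z\langle z\rangle^{8-2d}
+\frac{n^4}{\delta^2V}+\frac{V^{-1/3}}{\delta^2}\Big).
\]
This is $o(1)$, because $\sum_z\langle z\rangle^{8-2d}\pe n$ and $n^4\le V^{2/3}$.

Given $A$, the expected number of steps is $\pe\delta V^{1/3}$, and each $|P_i|$ has conditional second
moment $\pe\delta^{-3}$. Also $\E|A|^2\pe V$. So the second expectation is
$\pe(\delta V^{1/3})^{-2}=o(1)$.
\end{proof}

\subsection{The two compensators}

Fix $r$ and recall $f_r$ from \eqref{eq:alpha}. Set $S_i=D_i\cap(u_i+B_r)$ and
\[
W=\chi(q)\sum_i\Es(u_i,S_i),\qquad
\cp_r(A)=\sum_{v\in A}f_r^{(v)}=\sum_{v\in A}\sum_{y\sim v}\Es\big(y,\Cl^{[r]}(v)\big),
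\]
where $\Cl^{[r]}(v)$ is taken in $\omega_p$.

\begin{lemma}\label{lem:comp}
Both $\E\big|\widetilde\Delta-W\cp_r(A)/V\big|$ and $\E\big[(|A|/V)\,|\widetilde B-W|\big]$ are
$o_r(1)V^{-1/3}$.
\end{lemma}

\begin{proof}
In the term $(i,v,y)$ of $\widetilde\Delta$, replace the obstacle $A\cup D_i$ by
$S_i\cup\Cl^{[r]}(v)$. By \eqref{eq:off}, the error is at most the sum of $\tau_q(u_i-z)\tau_q(z-y)$
over $z\in D_i\setminus S_i$ and over $z\in A\setminus\Cl^{[r]}(v)$. We bound both parts by
Claim~\ref{clm:seeds} and Lemma~\ref{lem:loc}. The first has total expectation at most a constant times
\[
\E|A|\cdot\delta V^{-2/3}\chi(q)\sum_{z\notin B_r}T_p(z)\tau_q(z)=o_r(1)V^{-1/3}.
\]
The second has total expectation at most a constant times
\[
\delta V^{-2/3}\chi(q)\,\E\sum_{v\in A}\sum_{z\in A\setminus\Cl^{[r]}(v)}\tau_q(z-v)
\pe V^{-2/3}\,\E_p\Big[|\Cl|\sum_{z\in\Cl\setminus\Cl^{[r]}}\tau_q(z)\Big]=o_r(1)V^{-1/3}.
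\]
Next, by \eqref{eq:Es} and Lemma~\ref{lem:flat}, the deterministic function
\[
\mathcal E(z)=\max_{S,S'\subset B_{r+L}}
\Big|\tau_q^{S\cup(z+S')}(0,z)-\Es(0,S)\Es(0,S')\frac{\chi(q)}V\Big|
\]
satisfies $\|\mathcal E\|_1=o(\chi(q))$. So we may further replace the term $(i,v,y)$ by
$\Es(u_i,S_i)\Es(y,\Cl^{[r]}(v))\chi(q)/V$, at a total expected cost
$\pe\E|A|\,\delta V^{-2/3}\|\mathcal E\|_1=o(V^{-1/3})$. The new terms add up to $W\cp_r(A)/V$.

In $(|A|/V)\widetilde B$ we replace $A\cup D_i$ by $S_i$, and then use $\mathcal E$ with
$S'=\emptyset$. The errors due to $D_i\setminus S_i$ and to $\mathcal E$ obey the same bounds as
above. The error due to dropping $A$ is at most
\[
\E\Big[\frac{|A|}V\sum_i\sum_{z\in A}\tau_q(u_i-z)\chi(q)\Big]
\pe\frac{\E|A|^2}{V}\,\delta V^{-2/3}\chi(q)^2\pe V^{-2/3}\chi(q)=o(V^{-1/3}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:goal}}

Since $\cp_r(A)\le m|A|$, we can eliminate $W$ using Lemmas~\ref{lem:mart} and~\ref{lem:comp}. By
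Chebyshev's and Markov's inequalities, for each fixed $\zeta>0$,
\[
\PP\Big(\Big|\Delta_{A,B}-\frac{\cp_r(A)|B|}V\Big|>\zeta V^{1/3}\Big)=o_r(1)V^{-2/3}.
\]
Given $\omega_p$, each ordered pair of distinct components with at least $\eta V^{2/3}$ vertices equals
$(A,B)$ with probability at least $\eta^2V^{-2/3}$. Hence, with probability $1-o_r(1)$, every such pair
satisfies $|\Delta_{A,B}-\cp_r(A)|B|/V|\le\zeta V^{1/3}$.

Summing over all components and using Lemma~\ref{lem:mix},
\[
\E\sum_A\big(\cp_r(A)-\alpha_r|A|\big)^2
=V\sum_y\E_p\big[(f_r-\alpha_r)(f_r^{(y)}-\alpha_r);\,0\lr y\big]=o(V^{4/3}).
\]
Also $V^{-2/3}|\Cl_1|$ is tight by \eqref{eq:platp}. We may therefore replace $\cp_r(A)$ by
$\alpha_r|A|$. Let $n\to\infty$ and then $r\to\infty$, and recall from Lemma~\ref{lem:const} that
$\alpha_r\to(1-p_c)/\Cn_1$. \qed

\section{The slightly supercritical phase}\label{sec:super}

Throughout this section $\eps\to0$, and $\eps^3V\to\infty$ unless we say otherwise. We set
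\[
p=p_c+\eps,\qquad p^+=p+\gamma\eps,\qquad\xi=\eps^{-1/2},\qquad s=M\eps^{-2},
\]
where $M\ge1$ and $0<\gamma<\min(1/4,\Theta/6)$ are fixed. Implicit constants do not depend on $M$
or $\gamma$.

\subsection{The density of large clusters}

\begin{lemma}\label{lem:density}
On $\Z^d$ and on the torus,
$\Theta-o(1)\le\eps^{-1}\PP_p(|\Cl|\ge s)\le\Theta+O(1/M)+o(1)$.
\end{lemma}

\begin{proof}
For every $j\ge1$ we have
$\Mag(p,js)-\Mag(p,s)/j\le\PP_p(|\Cl|\ge s)\le\Mag(p,s)$. So it suffices to prove the bounds for
$\Mag(p,s)$ and all $M$. By \eqref{eq:compsup} it suffices to do so on $\Z^d$.

Fix a large $\lambda$ and take auxiliary tori $\T'$ whose volumes $V'$ satisfy
$\eps=(\Cn\lambda+o(1))V'^{-1/3}$. Let $M_1=\Cn'M/\Cn^2$ and
$\Phi(x)=\sum_ix_i\min(1,\lambda^2x_i/M_1)$. The function $\Phi$ is continuous on $\ell^2_\downarrow$
and at most a multiple of $\sigma_2$. Moreover $\sigma_2(\XX_n(\lambda))$ is bounded in $L^2$, by
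\eqref{eq:var}, \eqref{eq:tree} and \eqref{eq:platp}. Theorem~\ref{thm:window} thus gives
\[
\frac{\Mag_{\T'}(p,s)}{\eps}=\frac1{\eps V'}\,\E\sum_i|\Cl_i|\min(1,|\Cl_i|/s)
\longrightarrow\frac{\E\Phi(\ZZ_\lambda)}{\Cn\Cn'\lambda}
=\frac\Theta2\cdot\frac{\E\Phi(\ZZ_\lambda)}\lambda.
\]
To evaluate the limit, repeat this computation in $G(N,(1+\eps')/N)$ with $\eps'=\lambda N^{-1/3}$ and
$s'=M_1\eps'^{-2}$. Here we use the convergence to $\ZZ_\lambda$ from \cite{Ald} and the classical bound
$\E|\Cl|=O(N^{1/3})$. We find that $\E\min(1,|\Cl|/s')/\eps'\to\E\Phi(\ZZ_\lambda)/\lambda$.

In this random graph $|\Cl|$ is dominated by the total progeny $H$ of a branching process with offspring
law $\mathrm{Bin}(N,(1+\eps')/N)$. It has $\PP(H=\infty)\sim2\eps'$ and $\E[H;H<\infty]\sim1/\eps'$.
In the other direction, $\PP(|\Cl|\ge s')$ is at least the survival probability for the offspring law
$\mathrm{Bin}(N-\lceil s'\rceil,(1+\eps')/N)$, whose mean is $1+\eps'(1-M_1\lambda^{-3}+o(1))$. Hence
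\[
2-2M_1\lambda^{-3}\le\E\Phi(\ZZ_\lambda)/\lambda\le2+1/M_1.
\]
Finally, \eqref{eq:compsup} gives
$\limsup\eps^{-1}|\Mag_\Z(p,s)-\Mag_{\T'}(p,s)|\pe M/M'+e^{CM'}\lambda^{-3}$. Let $\lambda\to\infty$
and then $M'\to\infty$.
\end{proof}

Given a radius $\rho\le\infty$, which may depend on $\eps$, call a vertex $x$ \emph{marked} if
$|\Cl^{[\rho]}(x)|\ge s$ in $\omega_p$. Let $Z_Q$ be the number of marked vertices in a set $Q$. As in
\cite{HN}, intrinsic balls give concentration.

\begin{lemma}\label{lem:conc}
If $\eps^3|Q|\to\infty$, then $\E|Z_Q-\E Z_Q|=o(\eps|Q|)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil M'/\eps\rceil$. Let $E_x$ be the increasing event that the intrinsic ball of radius
$3\ell$ around $x$, taken within $x+B_\rho$, has at least $s$ vertices. It implies that $x$ is marked.
By \eqref{eq:thin}, $x$ is marked without $E_x$ with probability $\pe\eps M/M'$. If $E_x$ and $E_y$
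both occur, then either they occur disjointly or $y\in\Ball(x,6\ell)$. By the BK inequality and
\eqref{eq:short},
\[
\Var\sum_{x\in Q}\one_{E_x}\le|Q|\,\E_p|\Ball(0,6\ell)|\le|Q|e^{CM'}\chi(p_c-\eps)=o(\eps^2|Q|^2).
\]
Now let $M'\to\infty$.
\end{proof}

\subsection{Merging nearby large clusters}

Let $G$ be an induced subgraph of the torus. In this subsection all clusters and connections are taken
in $G$. For $\Lambda\subset G$, let $\Sep(\Lambda)$ be the number of ordered pairs $x,y\in\Lambda$ such
that the $p$-clusters of $x$ and $y$ both have at least $s$ vertices, but $x$ and $y$ are not connected
in $\omega_{p^+}$.

\begin{lemma}\label{lem:merge}
Let $R\to\infty$ with $R\le\min(\xi,n/20)$. Let $\Lambda_1,\dots,\Lambda_J$ be disjoint translates of
$B_R$ with $\Lambda_j+B_{5R}\subset G$. For every fixed integer $k\ge1$,
\[
\frac1J\sum_{j=1}^J\E\Sep(\Lambda_j)\pe\eps^2R^{2d}
\Big(\eps R^2+\frac1k+\frac{C_k|G|}{\gamma MJR^d}+o(1)\Big),
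\]
where $C_k$ depends only on $k$, $d$ and $L$.
\end{lemma}

Step 1 of the proof is a two-ghost bound in the spirit of \cite{AKN,Hut}. The shift by $k$ in Step 3,
which makes a triangle diagram small, goes back to \cite{AN,BA}.

\begin{proof}
Declare each vertex of $G$ a \emph{ghost} independently with probability $1/s$. For $t\in[p,p^+]$, call
a vertex \emph{green} if its $t$-cluster contains a ghost. In any subgraph this has probability at most
$\Mag(p^+,s)\pe\eps$. Let $\Dis_{x,y}$ be the event that $x$ and $y$ are green and in distinct
$t$-clusters, and let $\psi_t(x,y)$ be its probability. A cluster with at least $s$ vertices is green
with probability at least $1-e^{-1}$. So for every $t\in[p,p^+]$,
\begin{equation}\label{eq:seppsi}
\E\Sep(\Lambda)\pe\sum_{x,y\in\Lambda}\psi_t(x,y).
\end{equation}
Write $x'=x+ke_1$, and let $I_x$ be the straight path of $k$ unit steps from $x'$ to $x$. The constant
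$C_k$ may change from line to line.

\medskip\noindent\emph{Step 1: choice of $t$.}
Let $N_t$ be the number of green clusters. Opening an edge lowers $N_t$ by one if it joins two distinct
green clusters, and leaves it unchanged otherwise. By Russo's formula,
\[
\int_p^{p^+}\sum_{\text{edges }uv}\psi_t(u,v)\,dt\le\E[N_p-N_{p^+}].
\]
Since $N_p$ is at most the number of ghosts, $N_p-N_{p^+}$ is at most the number of ghosts that are
$p^+$-connected to another ghost. This has expectation $\pe\eps|G|/s$. So there is $t\in[p,p^+]$ at
which the integrand is $\pe|G|/(\gamma s)$. We fix this $t$ and write $\psi=\psi_t$.

On $\Dis_{x,x'}$, open the edges of $I_x$ one at a time and stop just before $x$ and $x'$ become
connected. The next edge then joins two distinct green clusters. Therefore
$\psi(x,x')\le C_k\sum_{uv\in I_x}\psi(u,v)$, and
\begin{equation}\label{eq:step1}
\sum_j\sum_{x\in\Lambda_j}\psi(x,x')\le\frac{C_k\eps^2|G|}{\gamma M}.
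\end{equation}

\medskip\noindent\emph{Step 2: a third green vertex.}
With $T=T_{p_c-\eps}$, we claim that for all $x,y,z$,
\begin{align}
\PP(\Dis_{x,y},\ z\text{ green})&\pe\eps^3+\eps^2T(x-z)+\eps^2T(y-z),\label{eq:three}\\
\PP(\Dis_{x,y},\ z\lr x)&\pe\eps^3+\eps^2T(x-z).\label{eq:three2}
\end{align}
Let $\ell=\lceil1/\eps\rceil$. Suppose first that $z$ is at intrinsic distance more than $2\ell$ from
both $x$ and $y$. The intrinsic balls of radius $\ell$ around $x,y,z$ are then disjoint, and each of them
contains a ghost or reaches distance $\ell$. Reveal them in turn, each in the graph with the earlier ones
deleted. By \eqref{eq:tail}, each costs a factor $O(\eps)$.

Suppose next that $z\in\Ball(x,2\ell)$. Take a geodesic $\pi$ from $x$ to a ghost. Follow a geodesic
from $z$ to $x$ until it first meets $\pi$, at $w$ say. We obtain four disjoint connections: from $x$ to
$w$ and from $w$ to $z$, each of length at most $2\ell$, from $w$ to a ghost, and from $y$ to another
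ghost. By the BK inequality and \eqref{eq:short}, this case contributes $\pe\eps^2T(x-z)$. The case
$z\in\Ball(y,2\ell)$ is symmetric, and it cannot occur in \eqref{eq:three2}.

\medskip\noindent\emph{Step 3: finding a subcritical path.}
Let $q=q_R$ as in Lemma~\ref{lem:lower}, so that $\chi(q)\pe R^2$. Fix $\Lambda=\Lambda_j$ and
$x\in\Lambda$. For $y\in\Lambda$, let $E_y$ be the event that
\begin{itemize}
\item $\Dis_{x,y}$ occurs,
\item $x'$ is joined to $y'$ by a $q$-open path with no green vertex, and
\item the $t$-cluster of $x$ contains no vertex of $I_y$.
\end{itemize}
Condition on the ghosts and their $t$-clusters. This determines the first and third events. The labels of
edges touching no green vertex are still independent and uniform. By Lemma~\ref{lem:lower} and
\eqref{eq:off}, there is $c>0$ such that
\begin{align*}
cR^{2-d}\psi(x,y)\le\PP(E_y)
&+\sum_z\PP(\Dis_{x,y},\ z\text{ green})\,\tau_q(x'-z)\tau_q(y'-z)\\
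&+\tau_q(x-y)\sum_{z\in I_y}\PP(\Dis_{x,y},\ z\lr x).
\end{align*}
As $R\le n$, \eqref{eq:platq} gives $\tau_q\pe g$. As $R^2\le1/\eps$, it also gives
$T\star\tau_q(z)\pe\langle z\rangle^{6-d}+(\eps^3V)^{-1}$. Sum over $y$ and use Step 2. The second term
contributes $\pe\eps^3R^4+\eps^2R^2\,T\star\tau_q(ke_1)$, and the third contributes
$\pe k(\eps^3R^2+\eps^2)=o(\eps^2R^2)$. Thus
\begin{equation}\label{eq:step3}
R^{-d}\sum_{y\in\Lambda}\psi(x,y)\pe R^{-2}\sum_{y\in\Lambda}\PP(E_y)
+\eps^2\Big(\eps R^2+\frac1k+o(1)\Big).
\end{equation}

\medskip\noindent\emph{Step 4: attaching the path.}
Let $\Pi$ be the set of $q$-open edges of the $q$-cluster of $x'$ that are pivotal, in $\omega_t$, for
$x'$ being green. On $E_y$ the vertex $x'$ is not green. Make the edges of $I_y$ $q$-open one at a time,
starting from $y'$, until $x'$ becomes green. This happens at the latest when $y$ is reached. The
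$t$-cluster of $x$ does not change. So in the new configuration $\Dis_{x,x'}$ occurs and the last
modified edge belongs to $\Pi$. Each edge lies in at most $k$ of the paths $I_y$, and hence
\[
\sum_{y\in\Lambda}\PP(E_y)\le C_k\sum_{y\in\Lambda}\sum_{e\in I_y}\PP(\Dis_{x,x'},\ e\in\Pi)
\le C_k\,\E\big[|\Pi|;\Dis_{x,x'}\big].
\]
Condition on $\omega_t$ and the ghosts, with $x'$ green. The pivotal edges are linearly ordered, and an
open path from $x'$ to the $i$th of them crosses all the earlier ones. Each $t$-open edge is
independently $q$-open with probability $q/t$. So the conditional expectation of $|\Pi|$ is at most
$\sum_{i\ge1}(q/t)^i\le1/(t-q)\pe R^2$. We conclude that
$\sum_y\PP(E_y)\le C_kR^2\psi(x,x')$.

Insert this in \eqref{eq:step3}, sum over $x$ and $j$, and use \eqref{eq:step1} and \eqref{eq:seppsi}.
\end{proof}

We apply Lemma~\ref{lem:merge} through the following observation. Suppose that $Q\subset\Lambda$ and
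$Q+B_\rho\subset G$. Let $A_Q$ be a $p^+$-cluster of $G$ containing as many marked vertices of $Q$ as
possible, and let $Z_Q^*$ be their number. Every marked vertex of $Q$ is separated from at least
$Z_Q-Z_Q^*$ others, so
\begin{equation}\label{eq:leader}
\Sep(\Lambda)\ge Z_Q(Z_Q-Z_Q^*).
\end{equation}

\subsection{Large clusters within the correlation length}

To merge clusters across a box of side $K\xi$, we shall need $M$ to be large in terms of $K$. The next
lemma permits this, because its $K$ does not depend on $M$.

\begin{lemma}\label{lem:boost}
For every $\gamma$ there is $K\ge1$ such that, for every $M$, on $\Z^d$,
\[
\PP_p\big(|\Cl^{[K\xi]}|\ge M\eps^{-2}\big)\ge(\Theta-\gamma-o(1))\eps.
\]
\end{lemma}

\begin{proof}
We may work on the torus of side $\lceil1/\eps\rceil$. Choose $k\ge1/\gamma$, then
$M_0\ge\max(1,C_k/\gamma^2)$, and put $s_0=M_0\eps^{-2}$. Let $\ell=\lceil M'/\eps\rceil$. If
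$|\Cl|\ge s_0>|\Cl^{[K\xi]}|$, then either the event in \eqref{eq:thin} occurs with $s_0$ in place of
$s$, or an open path from $0$ of length at most $3\ell$ leaves $B_{K\xi}$. By \eqref{eq:short} and
Theorem~\ref{thm:past}(ii), this has probability $\pe\eps(M_0/M'+e^{CM'}K^{-2})$. Choose $M'$, and then
$K\ge10$, so that it is at most $\gamma\eps$. Mark vertices using $\rho=K\xi$ and the threshold $s_0$.
By Lemma~\ref{lem:density}, a vertex is marked with probability at least $(\Theta-\gamma-o(1))\eps$.

Apply Lemma~\ref{lem:merge} with $M_0$, with $R=\lfloor\sqrt\gamma\,\xi\rfloor$ and $G=B_{2K\xi}$, and
with $J\asymp|G|/R^d$ disjoint boxes in $B_{K\xi}$. One of the boxes, $\Lambda$, satisfies
$\E\Sep(\Lambda)\pe\gamma\eps^2|\Lambda|^2$. Since $d>6$, we have $\eps^3|\Lambda|\to\infty$. By
Lemma~\ref{lem:conc}, $Z_\Lambda\ge(\Theta-2\gamma)\eps|\Lambda|$ with probability $1-o(1)$. Then
\eqref{eq:leader} gives $\E Z_\Lambda^*\ge(\Theta-C\gamma)\eps|\Lambda|$ for small $\eps$, where
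$C=C(d,L)$.

On the other hand, $G\subset x+B_{3K\xi}$ for $x\in\Lambda$. So for every $M$,
\[
\E Z_\Lambda^*\le M\eps^{-2}+|\Lambda|\,\PP_{p^+}\big(|\Cl^{[3K\xi]}|\ge M\eps^{-2}\big),
\]
and $M\eps^{-2}=o(\eps|\Lambda|)$. This proves the assertion with $\eps$, $K$ and $\gamma$ replaced by
$(1+\gamma)\eps$, $6K$ and a constant multiple of $\gamma$, which suffices.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:giant} and of \eqref{eq:theta}}

Fix $\gamma$ and take $K$ from Lemma~\ref{lem:boost}. Passing to subsequences, we may assume that one of
the following holds for all $n$.
\begin{enumerate}
\item[(a)] $n<100K\xi$. We regard the torus as a single \emph{block}, let $U=G$ be the torus, and take
$\rho=\infty$.
\item[(b)] $n\ge100K\xi$. We cut the torus into a grid of \emph{blocks} with sides in $[K\xi,2K\xi]$ and
take $\rho=K\xi$. For a given block, $U$ is its union with the $3^d-1$ surrounding blocks, and
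$G=U+B_{K\xi}$.
\end{enumerate}
In both cases, by Lemmas~\ref{lem:density} and~\ref{lem:boost}, for every $M$ a vertex is marked with
probability between $(\Theta-\gamma-o(1))\eps$ and $C\eps$, where $C=C(d,L)$.

Call the given block \emph{good} if two conditions hold. First, every block $F\subset U$ has
$Z_F\ge(\Theta-2\gamma)\eps|F|$. Second, a single $p^+$-cluster of $G$ contains at least $(1-\gamma)Z_F$
marked vertices of every block $F\subset U$. This event depends only on the labels in $G$.

\begin{claim}\label{clm:good}
For every $\zeta>0$ there is $M$ such that, for large $n$, each block is good with probability at least
$1-\zeta$.
\end{claim}

\begin{proof}
Let $N=\min(n,K\xi)$ and $R=\lfloor\kappa N\rfloor$, with $\kappa\le1/(20K)$ to be chosen. The blocks,
$U$ and $G$ all have sides of order $N$. Also $\eps R^2\le K^2\kappa^2$ and $\eps^3R^d\to\infty$. Refine
the blocks of $U$ into a grid of \emph{cells} with sides in $[R/4,R/2]$. Two adjacent cells lie in a
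common translate $\Lambda$ of $B_R$ with $\Lambda+B_{5R}\subset G$. Apply Lemma~\ref{lem:merge} with
$J=1$, $k\ge\kappa^{-2}$ and $M$ large in terms of $k$, $\kappa$ and $\gamma$. For large $n$ it gives
\[
\E\Sep(\Lambda)\pe K^2\kappa^2\eps^2R^{2d}.
\]
Let $\Omega$ be the event that $(\Theta-2\gamma)\eps|Q|\le Z_Q\le2C\eps|Q|$ for each of the
$O(\kappa^{-d})$ cells $Q$. By Lemma~\ref{lem:conc}, $\PP(\Omega)\to1$. By \eqref{eq:leader},
\[
\E[Z_Q-Z_Q^*;\Omega]\pe K^2\kappa^2\eps R^d.
\]
Suppose that $\Omega$ holds and that $A_Q\ne A_{Q'}$ for two adjacent cells. Then
$\Sep(\Lambda)\succeq\eps^2R^{2d}$. Indeed, this follows from \eqref{eq:leader} if $Z^*\le Z/2$ in one
of the two cells, and from $\Sep(\Lambda)\ge Z_Q^*Z_{Q'}^*$ otherwise. By Markov's inequality,
$\PP(\Omega,\ A_Q\ne A_{Q'})\pe K^2\kappa^2$.

Fix a cell $Q_0$. Every cell $Q$ is linked to it by a chain of $O(1/\kappa)$ adjacent cells, so
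$\PP(\Omega,\ A_Q\ne A_{Q_0})\pe K^2\kappa$. Summing over the cells, the number of marked vertices of $U$
outside $A_{Q_0}$ has expectation $\pe K^2\kappa\,\eps N^d$ on $\Omega$. If $\Omega$ holds and the block
is not good, this number is $\succeq\gamma\eps N^d$. So the block fails to be good with probability
$\pe K^2\kappa/\gamma+o(1)$. Choose $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giant}]
We show that, for large $n$,
\begin{equation}\label{eq:lowergiant}
\PP\big(|\Cl_1(p^+)|\ge(1-\gamma)^2(\Theta-2\gamma)\eps V\big)\ge1-\gamma.
\end{equation}
In case (a) this follows from Claim~\ref{clm:good} with $\zeta=\gamma$.

In case (b), the clusters attached to two adjacent good blocks each contain more than half of the marked
vertices of either block. So they lie in the same component of the torus. The good blocks form a site
percolation with bounded range of dependence. By the theorem of Liggett, Schonmann and Stacey
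\cite{LSS}, it dominates a Bernoulli site percolation whose density tends to $1$ as $\zeta\to0$. Apply
the Peierls argument in at most $d$ coordinate planes. For small $\zeta$ it shows that any two blocks are
joined by a path of good blocks with probability at least $1-\gamma^2$, whatever the number of blocks. By
Markov's inequality, with probability at least $1-\gamma$ the blocks so joined to a fixed block have
total volume at least $(1-\gamma)V$. This gives \eqref{eq:lowergiant}.

Apply \eqref{eq:lowergiant} with $\eps/(1+\gamma)$ in place of $\eps$ and let $\gamma\to0$. We get
$(\Theta-|\Cl_1(p)|/(\eps V))_+\to0$ in probability, and hence in $L^1$. On the other hand, by
Lemma~\ref{lem:density}, for every $M$,
\[
\E_p\big[|\Cl_1|+|\Cl_2|\big]\le2s+V\,\PP_p(|\Cl|\ge s)\le\big(\Theta+O(1/M)+o(1)\big)\eps V.
\]
Together these two bounds give both limits in $L^1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:theta}]
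The upper bound follows from Lemma~\ref{lem:density}. For the lower bound, Lemma~\ref{lem:compare} gives
$\E_p|\Cl_1|/V\le k/V+\PP_p(|\Cl_\Z|\ge k)$ for all $k$. Hence $\limsup_n\E_p|\Cl_1|/V\le\theta(p)$ for
fixed $p$. Given $\eps_j\to0$, choose increasing $n_j$ so large that $\eps_j^3n_j^d\to\infty$ and
$\E_{p_c+\eps_j}|\Cl_1|/n_j^d\le\theta(p_c+\eps_j)+\eps_j^2$. Then apply Theorem~\ref{thm:giant}.
\end{proof}

\section{Estimates involving the IIC}\label{sec:iic}

\subsection{Proof of Lemma~\ref{lem:mix}}

Let $f$ be local with $|f|\le1$, and let $\eta>0$. We shall find $R$ such that
\begin{equation}\label{eq:mix1}
\big|\E_p[f-\nu(f);\,H,\ 0\lr y]\big|\le4\eta\,\PP_p(H,\ 0\lr y)
\end{equation}
for all $p$ close enough to $p_c$, all $y\notin B_R$, and all events $H$ determined by edges with no
endpoint in $B_R$, on $\Z^d$ and on all large tori. This implies the lemma. Indeed, for distant $y$,
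apply \eqref{eq:mix1} at $0$ with $H$ ranging over the level sets of $f_2^{(y)}$, and then at $y$ with
$H$ the sure event. The other $y$ contribute $O(1)=o(\chi(p))$.

By Theorem~\ref{thm:past}(v) there is $r$ such that $f$ depends only on edges inside $B_r$ and
\begin{equation}\label{eq:mix2}
\big|\E_{p_c}[f-\nu(f);\,0\lr U\off S]\big|\le\eta\,\PP_{p_c}(0\lr U\off S)
\end{equation}
for all $U,S$ disjoint from $B_r$. Otherwise, a violating pair for each $r$ would contradict that
theorem. Let $R>r+2L$. There are only finitely many such events with $S\supset B_R^c$, and they depend
on edges inside $B_R$. For these, \eqref{eq:mix2} holds with $2\eta$ for all $p$ near $p_c$, also on
large tori.

Reveal the edges with no endpoint in $B_R$, the cluster $Y$ of $y$ off $B_{r+L}$, and all edges touching
$Y$. Let $U$ be the set of vertices of $B_{r+L}$ joined to $Y$ by an open edge. Then
$U\cap B_r=\emptyset$, and $0\lr y$ if and only if $0\lr U$ off $Y$. The edges inside $B_R\setminus Y$ are
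unrevealed. So \eqref{eq:mix2}, with $2\eta$, applies conditionally to
$E=\{0\lr U\off Y\cup B_R^c\}$.

On $\{0\lr y\}\setminus E$ we have $U\ne\emptyset$, and $0$ is connected to $B_{R-L}^c$ inside
$B_R\setminus Y$. The event $H\cap\{U\ne\emptyset\}$ does not depend on the edges inside $B_{r+L}$, and
opening all of them gives $0\lr y$. Therefore
\[
\PP_p(H,\ 0\lr y,\ E^c)\le C(r)\,\PP_p(0\lr B_{R-L}^c)\,\PP_p(H,\ 0\lr y).
\]
By Theorem~\ref{thm:past}(ii), $C(r)\PP_p(0\lr B_{R-L}^c)\le\eta$ if we take $R$ large and then $p$
close to $p_c$. This proves \eqref{eq:mix1}. \qed

\subsection{Proof of Lemma~\ref{lem:loc}}

On $\Z^d$ the first sum is $\pe\sum_{z\notin B_r}\langle z\rangle^{6-2d}\pe r^{6-d}$. On the torus,
\eqref{eq:platq} and \eqref{eq:platp} give additional terms of order
$n^4\chi(q)/V+V^{-1/3}\|h\|_1$. These are $o(1)$, since $\|h\|_1\pe n^2+\chi(q)=o(V^{1/3})$.

For the second bound fix $k<r$. By \eqref{eq:tree} and the first bound, the vertices $z\notin B_k$
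contribute $o_k(1)\chi(p)$. Now let $z\in B_k\cap(\Cl\setminus\Cl^{[r]})$ and $x\in\Cl$. A self-avoiding
open path from $0$ to $z$ leaves $B_r$. Split it at the vertex where an open path from $x$ first meets
it. One half joins $B_k$ to $B_r^c$, and the other half extends to a disjoint path from $B_k$ to $x$. By
the BK inequality, these $z$ contribute $\pe|B_k|^2\chi(p)\PP_p(B_k\lr B_r^c)$. The last probability
converges to its critical value, which tends to $0$ as $r\to\infty$. Let $r\to\infty$ and then
$k\to\infty$. The same argument applies off a set of edges. \qed

\subsection{Two distinct large clusters}

As in \cite[Section 4]{BN}, we pass from one cluster to two by conditioning on the first and discarding
its distant part.

\begin{lemma}\label{lem:two}
For every $u\sim0$ and every finite edge set $F$ there is $\beta(u,F)\ge0$ such that, in the subcritical
limit and with all connections taken off $F$,
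\[
\sum_{x,y}\big|\PP_q(0\lr x,\ u\lr y,\ 0\nlr u)-\beta(u,F)\tau_q(x)\tau_q(y-u)\big|=o(\chi(q)^2).
\]
Moreover $\sum_{u\sim0}\beta(u,\emptyset)=\alpha$.
\end{lemma}

\begin{proof}
With clusters taken off $F$, the probability equals $\E_q[\tau_q^{F\cup\Cl}(u,y);\,x\in\Cl]$. By
\eqref{eq:off} and Lemma~\ref{lem:loc}, replacing $\Cl$ by $\Cl^{[r]}$ in the superscript costs
$o_r(1)\chi(q)^2$ in total. By \eqref{eq:Es}, we may then replace $\tau_q^{F\cup\Cl^{[r]}}(u,y)$ by
$\Es(u,F\cup\Cl^{[r]})\tau_q(y-u)$ at a total cost $o(\chi(q)^2)$. Working off $F$ amounts to
conditioning on $E_F$. So by Lemma~\ref{lem:mix}, $\E_q[\Es(u,F\cup\Cl^{[r]});\,x\in\Cl]$ equals
$\beta_r\tau_q(x)$ up to errors that sum over $x$ to $o(\chi(q))$, where
\[
\beta_r=\nu\big(\one_{E_F}\Es(u,F\cup\Cl^{[r]})\big)/\PP_{p_c}(E_F).
\]
The sequence $\beta_r$ is non-increasing, and we let $\beta(u,F)$ be its limit. The last assertion is
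the definition \eqref{eq:alpha}.
\end{proof}

Put $\beta(u)=\beta(u,\emptyset)\one_{u\sim0}$. By Russo's formula and translation invariance,
$(1-q)\partial_q\tau_q(z)$ is the sum of $\PP_q(0\lr x,\ u\lr x+z,\ 0\nlr u)$ over $x$ and $u\sim0$.
Hence, in the subcritical limit,
\begin{equation}\label{eq:ode}
\big\|(1-q)\partial_q\tau_q-\tau_q\star\beta\star\tau_q\big\|_1=o(\chi(q)^2),\qquad
(1-q)\chi'(q)=(\alpha+o(1))\chi(q)^2.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:const}}

We work on $\Z^d$ and write $\chi=\chi(q)$. By \eqref{eq:ode}, the derivative of $1/\chi$ tends to
$-\alpha/(1-p_c)$. Integrating up to $p_c$ gives $1/\chi=(\alpha/(1-p_c)+o(1))(p_c-q)$.
Theorem~\ref{thm:past}(i) forces $\alpha>0$, and the first part of \eqref{eq:sub} follows.

For a finite vertex set $S$ put
\[
\Cut_q(S)=\chi^{-2}\sum_{x,y}\big(\tau_q(y-x)-\tau_q^S(x,y)\big).
\]
Conditioning on $\Cl$ shows that $\PP_q(x,y\in\Cl)=\tau_q(y-x)-\E_q\tau_q^{\Cl}(x,y)$. Thus
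$\E_q|\Cl|^2=\chi^2\,\E_q\Cut_q(\Cl)$. Let $S^-$ be the set of points of $S$ that precede $0$ in the
lexicographic order, and put
\[
\phi_q(S)=\Cut_q(S^-\cup\{0\})-\Cut_q(S^-),
\]
which lies in $[0,1]$ by \eqref{eq:off}. Telescoping gives $\Cut_q(S)=\sum_{z\in S}\phi_q(S-z)$. By
translation invariance,
\begin{equation}\label{eq:second}
\E_q|\Cl|^2/\chi^3=\E_q\big[|\Cl|\,\phi_q(\Cl)\big]/\chi.
\end{equation}
We need two properties of $\phi_q$.

First, $\phi_q(S)$ converges as $q\uparrow p_c$ for each finite $S$. To see this, delete the edges
touching $S$ one at a time. Deleting the edge $uv$ lowers $\sum_{x,y}\PP_q(x\lr y)$, term by term, by a
total of $2q\sum_{x,y}\PP_q(v\lr x,\ u\lr y,\ u\nlr v)$. Here connections are taken off $uv$ and off the
edges deleted earlier. Divided by $\chi^2$, this converges by Lemma~\ref{lem:two}. Deleting the then
isolated vertices of $S$ contributes $|S|/\chi^2\to0$. So $\Cut_q(S)$ converges.

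Second, uniformly in $S$ and $q$,
\begin{equation}\label{eq:lip}
|\phi_q(S)-\phi_q(S\cup\{z\})|\pe g(z).
\end{equation}
We may assume that $z\notin S$ and that $z$ precedes $0$. Let $I_D$ be the indicator that $x\lr y$ off
$S^-\cup D$. The difference in \eqref{eq:lip} is
$\chi^{-2}\sum_{x,y}\E_q[I_\emptyset-I_{\{0\}}-I_{\{z\}}+I_{\{0,z\}}]$. The bracket vanishes unless the
four indicators are $(1,0,0,0)$ or $(1,1,1,0)$. In the first case a self-avoiding open path from $x$ to
$y$ visits both $0$ and $z$, which contributes at most $2\tau_q(z)$. In the second case the clusters of
$x$ and $y$ off $S^-\cup\{0,z\}$ are distinct, and each is joined by open edges to both $0$ and $z$. By
the BK inequality and \eqref{eq:tree}, this contributes at most
$T_q(z)^2\pe\langle z\rangle^{8-2d}\le g(z)$.

By \eqref{eq:lip} and Lemma~\ref{lem:loc}, replacing $\phi_q(\Cl)$ by $\phi_q(\Cl^{[r]})$ changes
\eqref{eq:second} by $o_r(1)$. The set $\Cl^{[r]}$ takes finitely many values. So the modified expression
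converges as $q\uparrow p_c$, by the first property and Lemma~\ref{lem:mix}. Hence \eqref{eq:second} has
a limit $\Cn_2\le1$. Finally, Theorem~\ref{thm:past}(i) gives $\chi\le C\sqrt k+\E_q|\Cl|^2/k$ for all
$k>0$. Taking $k=(\chi/2C)^2$ shows that $\Cn_2>0$. \qed

\subsection{Proof of Lemma~\ref{lem:flat}}

For a function $\mu$ on the torus let $\mathsf d(\mu)=\frac12\max_x\|\mu-\mu(\cdot-x)\|_1$. This is a
seminorm. On probability measures it is Dobrushin's contraction coefficient, so it is at most $1$ and
$\mathsf d(\mu\star\mu')\le\mathsf d(\mu)\mathsf d(\mu')$. Averaging over $x$ gives
$\|\mu-1/V\|_1\le2\mathsf d(\mu)$. It therefore suffices to show that $\mathsf d(\tau_q/\chi(q))\to0$.

Let $R=\lfloor n/9\rfloor$. For $u\in[q_R,q]$, parametrize $\mu=\tau_u/\chi(u)$ by $t=\log\chi(u)$. Since
$\chi(q_R)\asymp n^2\ll\chi(q)$, the range of $t$ is an interval whose length tends to infinity. At
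$u=q_R$, Lemma~\ref{lem:lower} gives $\mu\succeq1/V$ on $B_{3R}$. Any two translates of $B_{3R}$ in the
torus share order $V$ vertices. So initially $\mathsf d(\mu)\le1-c$ for some constant $c>0$.

Every sequence $u\in[q_R,q]$ is in the subcritical limit, so \eqref{eq:ode} holds uniformly in $u$. It
yields
\[
\frac{d\mu}{dt}=\frac{\partial_u\tau_u}{\chi'(u)}-\mu=\mu\star\frac\beta\alpha\star\mu-\mu+o(1)
\quad\text{in }\ell^1.
\]
Thus $\mathsf d=\mathsf d(\mu)$ is Lipschitz in $t$, with upper right derivative at most
$\mathsf d^2-\mathsf d+o(1)$. Fix $\eta\in(0,c)$. For large $n$ this bound is below a negative constant
whenever $\mathsf d\in[\eta,1-\eta]$. So $\mathsf d$ reaches $[0,\eta]$ within a bounded time and stays
there. \qed

\section{Near-critical estimates}\label{sec:near}

\subsection{Lifting the torus cluster}

We use a form of the coupling of \cite{BS,HH}. Explore the cluster of $0$ in $\Z^d$ breadth first, but
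examine an edge from a discovered vertex to a vertex $u$ only if no vertex congruent to $u$ modulo $n$
has been discovered. This yields an open tree $\mathcal T$. No two examined edges have the same
projection, so the procedure projects to a breadth-first exploration of the torus cluster. Hence
$|\Cl_\T|=|\mathcal T|\le|\Cl_\Z|$, the height of $\mathcal T$ is the intrinsic radius of $\Cl_\T$, and
\begin{equation}\label{eq:periodize}
\tau_q^\T(x)\le\sum_{k\in\Z^d}\tau_q^\Z(x+nk).
\end{equation}
We shall also use that, for $j\in\{2,4\}$ and fixed $c>0$,
\begin{equation}\label{eq:images}
\sum_{k\ne0}|nk|^{j-d}e^{-c\sqrt\eps|nk|}\pe n^{j-d}\sum_{i\ge1}i^{j-1}e^{-c\sqrt\eps ni}
\pe\frac{\eps^{-j/2}}V.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:apriori}}

The recursion below is that of Kozma and Nachmias \cite{KN09}. Let $\Gamma_p(\ell)$ be the supremum of
$\PP_p(\rad(x)\ge\ell)$ over all subgraphs of $\Z^d$ and of the tori. For all integers $\ell\ge1$ and all
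$s>0$,
\begin{equation}\label{eq:KN}
\PP_p\big(\rad(x)\ge3\ell,\ |\Ball(x,3\ell)|\le s\big)\le(s/\ell)\,\Gamma_p(\ell)^2.
\end{equation}
Indeed, on this event one of the intrinsic spheres of radii $\ell+1,\dots,2\ell$ has at most $s/\ell$
vertices. Reveal the spheres up to the first such one. It is non-empty with probability at most
$\Gamma_p(\ell)$. One of its vertices must then have radius at least $\ell$ in the graph with the earlier
spheres deleted.

By the coupling, the volume tail of Theorem~\ref{thm:past}(i) holds on all these subgraphs. So
$\Gamma_{p_c}(3\ell)\le Cs^{-1/2}+(s/\ell)\Gamma_{p_c}(\ell)^2$. If $\Gamma_{p_c}(\ell)\le A/\ell$, then
the choice $s=A^{-4/3}\ell^2$ gives $\Gamma_{p_c}(3\ell)\le(C+1)A^{2/3}/\ell\le A/(3\ell)$, provided $A$ is
a large constant. By induction and monotonicity, $\Gamma_{p_c}(\ell)\pe1/\ell$.

A geodesic of $\omega_p$ that is $p_c$-open is also a geodesic of $\omega_{p_c}$. As in \eqref{eq:short},
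it follows that $\Gamma_p(\ell)\le(p/p_c)^\ell\Gamma_{p_c}(\ell)\pe1/\ell$ for $\ell\le\lceil1/\eps\rceil$.
This gives the first bound of \eqref{eq:tail} and, with \eqref{eq:KN}, also \eqref{eq:thin}. For such
$\ell$, \eqref{eq:short} with $q=p_c(1-\frac1{2\ell})$ gives $\E_p|\Ball(x,\ell)|\pe\ell$. So
$\PP_p(|\Cl(x)|\ge k)\pe1/\ell+\ell/k$. Taking $\ell=\lceil\min(\sqrt k,1/\eps)\rceil$ gives the second
bound of \eqref{eq:tail}.

The two-point bounds are derived as in \cite{HMS}. The first bound of \eqref{eq:platq} follows from
Theorem~\ref{thm:past}(iii), \eqref{eq:periodize} and \eqref{eq:images}. Next let
$\ell=\lceil1/\eps\rceil$. If $0\lr x$, then either $x\in\Ball(0,2\ell)$, or the intrinsic balls of
radius $\ell$ around $0$ and $x$ are disjoint and both reach distance $\ell$. Hence
$\tau_{p_c+\eps}\pe\tau_{p_c-\eps}+\eps^2$. Taking $\eps$ to be a large multiple of $V^{-1/3}$ gives
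$\tau_p\pe g+V^{-2/3}$, and so $\chi(p)\pe V^{1/3}$, for $p\le p_c+O(V^{-1/3})$. Finally, if
$\tau\pe g+b$ for a number $b$, then splitting $\tau$ into two non-negative parts gives
$\tau\star\tau\pe g\star g+b\|\tau\|_1$. This yields the bounds on $T_q$ and $T_p$. \qed

\subsection{Proof of Lemma~\ref{lem:compare}}

The stochastic domination was shown above. Let $Y$ be the set of vertices outside $\mathcal T$ that are
joined to $\mathcal T$ by an open edge. Then $\Cl_\Z\setminus\mathcal T$ is the union of the clusters off
$\mathcal T$ of the vertices of $Y$. Given $\mathcal T$ and $Y$, the edges not touching $\mathcal T$ are
unexamined. An open edge from $\mathcal T$ to $u\in Y$ was never examined, so $u+nk\in\mathcal T$ for some
$k\ne0$. Theorem~\ref{thm:past}(iii) gives $T_q^\Z(x)\pe\langle x\rangle^{4-d}e^{-c\sqrt\eps|x|}$. So by
\eqref{eq:tree} and \eqref{eq:images},
\[
\E_q|Y|\le\sum_{k\ne0}\sum_u\PP_q(0\lr u,\ 0\lr u+nk)\le\chi_\Z(q)\sum_{k\ne0}T_q^\Z(nk)
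\pe\frac1{\eps^3V}.
\]
With $D=|\Cl_\Z|-|\mathcal T|$ we have $\E_qD\le\chi_\Z(q)\E_q|Y|$, which is the first bound of
\eqref{eq:compsub}. The second follows from $|\Cl_\Z|^2-|\mathcal T|^2\le2D^{1/2}|\Cl_\Z|^{3/2}$, the
Cauchy--Schwarz inequality and \eqref{eq:tree}.

The left side of \eqref{eq:compsup} is at most $\E_p[\min(1,D/s);\,|\mathcal T|<s]$. By \eqref{eq:thin},
trees of height at least $3\ell$ contribute $\pe\eps M/M'$. For the other trees, the conditional
expectation of $\min(1,D/s)$ is at most $|Y|\Mag_\Z(p,s)\pe\eps|Y|$. Moreover, for these trees the three
disjoint paths linking $0$, $u$ and $u+nk$ to a common vertex can be taken of length at most $6\ell$. By
the BK inequality and \eqref{eq:short}, the computation above gives
$\E_p[|Y|;\ \text{height}<3\ell]\pe e^{CM'}/(\eps^3V)$. \qed

\subsection{Proof of Lemma~\ref{lem:lower}}

By Russo's formula and the BK inequality, for $q\le p_c$ and $x\in B_{3R}$,
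\[
\partial_q\PP_q(0\lr x\text{ in }B_{4R})\pe g\star g(x)\pe R^2g(x).
\]
Integrate from $q_R$ to $p_c$, use Theorem~\ref{thm:past}(iv), and take $c_0$ small. \qed

\end{document}
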